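# Entire curves without rational curves: a $p$-adic counterexample to Cherry's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cherry conjectured that a smooth projective variety over a non-Archimedean field which receives a non-constant analytic map from the affine line must contain a rational curve. We disprove this over every complete algebraically closed field of mixed characteristic. The counterexamples are smooth hypersurfaces in $\mathbb P^7$ over $\mathbb Q_p$. We also construct Zariski dense $p$-adic entire curves on K3 surfaces, and on $n$-folds of Kodaira dimension $n-1$ for every $n\ge2$.

## 1. Introduction

Let $K$ be an algebraically closed field, complete for a non-trivial non-Archimedean absolute value. An *entire curve* in a variety $X$ is a non-constant analytic map $\mathbb A^1\to X$. Such curves are much scarcer over $K$ than over $\mathbb C$, and the guiding expectation has been that rational curves account for their existence.

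**Conjecture** (Cherry [Ch94, Ch96]; see [RV, Conjecture 1]). *A smooth projective variety over $K$ that contains no rational curve contains no entire curve.*

The conjecture is known for curves (Berkovich [Be]), for subvarieties of abelian varieties (Cherry [Ch94]), and for large classes of surfaces (Cherry [Ch93]). Further non-existence and degeneracy theorems are due to Cherry–Ru [CR], An–Cherry–Wang [ACW], Javanpeykar–Vezzani [JV] and Morrow [Mo].

The results on complements of divisors by An–Wang–Wong [AWW], An–Levin–Wang [ALW] and Levin–Wang [LW] fit the same picture. For example, Levin and Wang show that the complement of two transversal ample curves in a rational ruled surface contains an entire curve exactly when it contains an algebraic affine line.

We show that the conjecture is false.

**Theorem A.** *Let $p$ be any prime. For every sufficiently large $d$ there is a smooth hypersurface $X\subset\mathbb P^7$ of degree $d$ over $\mathbb Q_p$ such that:*

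1. *$X$ contains no rational curve over any algebraically closed extension of $\mathbb Q_p$;*
2. *$X$ contains an entire curve defined over $\mathbb Q_p$.*

*The Zariski closure of this entire curve is a Kummer threefold.*

Thus Cherry's conjecture fails over $\mathbb C_p$, and over every $K$ of characteristic $0$ and residue characteristic $p$. The entire curve comes from the following existence theorem.

**Theorem B.** *Let $E/\mathbb Q_p$ be an elliptic curve with a smooth proper model $\mathcal E/\mathbb Z_p$, with a rational point of order $2$, and without complex multiplication. Let $g\ge1$. If an abelian scheme over $\mathbb Z_p$ is isomorphic to $\mathcal E^g$ modulo a sufficiently high power of $p$, and $A$ is its generic fibre, then $A/\{\pm1\}$ contains a Zariski dense entire curve defined over $\mathbb Q_p$.*

For example, take $E:y^2=x(x+1)(x+16)$. The Kummer K3 surface of $E\times E$ has a Zariski dense $p$-adic entire curve for every $p\ne3,5$.

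The analogue of the Green–Griffiths conjecture predicts that entire curves in varieties of general type are never Zariski dense. Our last theorem shows that no smaller Kodaira dimension suffices.

**Theorem C.** *Let $n\ge2$ and $p\equiv7\pmod 8$. Every smooth projective model of the $n$-fold*
$$y^2=(x^3-x)\prod_{i=1}^{n-1}(t_i^5+t_i)$$
*has Kodaira dimension $n-1$ and contains a Zariski dense entire curve defined over $\mathbb Q_p$.*

We do not decide Cherry's conjecture in equal characteristic, or for varieties defined over number fields. Theorem A does not contradict [JV, Conjecture 1.1], because $X$ receives a non-constant map from an abelian variety.

**The method.** An entire curve in $A/\{\pm1\}$ arises from a map $f:Y\to A$, where $Y$ is a hyperelliptic curve $w^2=F(z)$ of infinite genus and $f(z,-w)=-f(z,w)$. We build $Y$ as an infinite chain of pieces of algebraic curves. A small $\operatorname{Lie}A$-valued form on one piece integrates to a map into $A$ if its de Rham class lies in a certain lattice over $\mathbb Z$. This lattice comes from morphisms in characteristic $p$. Thanks to Frobenius, its $p$-adic closure is *open*. So the period conditions can be met one at a time, by arbitrarily small global corrections. On the other hand, Pirola [Pi] proved that a very general abelian threefold contains no algebraic hyperelliptic curve.

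Frobenius was used by Bogomolov and Tschinkel [BT] to produce rational curves on Kummer surfaces over finite fields. Lemma 2.1 below is a crude form of Kedlaya's reduction of differentials [Ke]. The multiplication by $p^n$ in Lemma 2.2 follows Drinfeld's proof of the Serre–Tate theorem [Ka2].

**Conventions.** Analytic spaces are rigid spaces over $\mathbb Q_p$, and radii lie in $p^{\mathbb Q}$. We write $|\cdot|_r$ for the Gauss norm of radius $r$. On a curve with an involution $\iota$, a function, form or map to an abelian variety is *odd* if $\iota$ changes its sign.

A meromorphic map from $\mathbb A^1$ to a projective variety is analytic. Hence the existence of a Zariski dense entire curve is a birational invariant of projective varieties. Zariski density amounts to linear independence of certain power series, so it persists under extension of the ground field.

## 2. Maps from pieces of hyperelliptic curves

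Fix an elliptic curve $E_0/\mathbb F_p$. An abelian variety over $\mathbb F_p$ is *of type $E_0$* if it is isogenous over $\mathbb F_p$ to a power of $E_0$.

For smooth proper schemes over $\mathbb Z_p$ we identify the de Rham cohomology of the generic fibre with the rational crystalline cohomology of the special fibre [BO]. It is then functorial for morphisms of special fibres. In particular it carries a Frobenius $\varphi$.

Let $A/\mathbb Q_p$ be an abelian variety of dimension $g$ with good reduction $A_0$ of type $E_0$. Put $\mathrm{Fil}=H^0(A,\Omega^1)$. We shall use the condition
$$H^1_{\rm dR}(A)=\mathrm{Fil}\oplus\varphi(\mathrm{Fil}).\tag{$*$}$$

Let $\mathfrak a=\operatorname{Lie}A$, with a fixed norm, and let $\omega$ be the canonical $\mathfrak a$-valued invariant form on $A$. Fix a small closed ball in $\mathfrak a$ on which $\exp$ is defined. It is an analytic homomorphism into the kernel of reduction, and $\exp^*\omega=dv$, where $v$ is the identity function of $\mathfrak a$.

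A **model curve** is a smooth projective curve with a chosen equation
$$C:\ y^2=P(u),\qquad P\in\mathbb Q_p[u]\text{ separable},\quad \deg P=2\gamma+1\ge3,\quad P(0)=0,$$
such that $C$ has good reduction $C_0$ and the Jacobian $J_0$ of $C_0$ is of type $E_0$. The equation itself need not have good reduction. Put
$$C[R]=\{R^{-1}\le|u|\le R\}\subset C,\qquad H_C=\bigoplus_{i=0}^{2\gamma-1}\mathbb Q_p\,u^i\frac{du}{y}.$$
The space $H_C$ maps isomorphically to $H^1_{\rm dR}(C\setminus\infty)=H^1_{\rm dR}(C)$.

The odd functions on $C[R]$ are the $b(u)y$, and the odd forms are the $a(u)\,du/y$, with $a,b$ analytic on the annulus. We norm them by the supremum norms of $b$ and $a$.

**Lemma 2.1.** *There is $M>1$ such that, for each $R\ge1$, every odd form $\eta$ on $C[MR]$ can be written on $C[R]$ as*
$$\eta=\Pi(\eta)+d\,h(\eta),$$
*where $\Pi(\eta)\in H_C$ and $h(\eta)$ is an odd function. The maps $\Pi$ and $h$ are linear and continuous. The map $\Pi$ is the identity on $H_C$ and kills the differentials of odd functions on $C[MR]$.*

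*Proof.* Write $P=\sum_{j=1}^{2\gamma+1}c_ju^j$. Then
$$d(u^iy)=\sum_{j=1}^{2\gamma+1}\Big(i+\frac j2\Big)c_j\,u^{i+j-1}\frac{du}{y}.$$
The extreme terms $u^i$ and $u^{i+2\gamma}$ have the non-zero coefficients $(2i+1)c_1/2$ and $(2i+2\gamma+1)c_{2\gamma+1}/2$. Therefore
$$\mathbb Q_p[u^{\pm1}]\frac{du}y=H_C\oplus d\big(\mathbb Q_p[u^{\pm1}]\,y\big).$$

We reduce $u^n\,du/y$ by successively cancelling its highest term if $n\ge2\gamma$, or its lowest term if $n<0$. This takes at most $|n|$ steps. Apart from fixed constants, the divisions are by distinct odd integers of the same sign and of size at most $2|n|$. Their product divides $(2|n|)!$, so its $p$-adic absolute value is at least $p^{-2|n|}$.

Hence, for some $M$ depending only on $P$,
$$u^n\,du/y=\nu_n+d(b_ny),\qquad\nu_n\in H_C,$$
where the exponents of $b_n$ lie in $[-|n|,|n|]$, and all coefficients of $\nu_n$ and $b_n$ have absolute value at most $M^{|n|}$.

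If $\eta=\sum a_nu^n\,du/y$ is defined on $C[MR]$, then $|a_n|(MR)^{|n|}\to0$. So $\Pi(\eta)=\sum a_n\nu_n$ and $h(\eta)=\sum a_nb_ny$ converge and define bounded operators. The last assertion holds for Laurent polynomials, and in general by continuity. ∎

We enlarge $M$ so that two further conditions hold:

- the non-zero roots of $P$ satisfy $M^{-1}<|u|<M$;
- $C[M]$ contains all points outside the residue classes of the two points $u=0$ and $u=\infty$.

Then $P$ maps $\{|u|\le M^{-1}\}$ isomorphically onto a disc. Consequently
$$\{|u|\le M^{-1}\}\subset C\ \text{ is a closed disc with coordinate }y,\text{ on which }|y|^2=|c_1u|.\tag{2.1}$$

Let $L=\operatorname{Hom}_{\mathbb F_p}(J_0,A_0)$, a free abelian group of finite rank. Through the Abel–Jacobi map based at $\infty$, we regard each $\lambda\in L$ as an odd morphism $C_0\to A_0$. Let $\nu_\lambda\in H_C\otimes\mathfrak a$ be the form whose class is $\lambda^*[\omega]$. It depends additively on $\lambda$.

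We say that a map $f$ from a subdomain of $C$ to $A$ *reduces to* $\lambda$ if $\overline{f(x)}=\lambda(\bar x)$ for all $\overline{\mathbb Q}_p$-points $x$ of its domain.

**Lemma 2.2.**

(a) *If $(*)$ holds, the forms $\nu_\lambda$ span $H_C\otimes\mathfrak a$ over $\mathbb Q_p$.*

(b) *For each $R\ge1$ there is an integer $N\ge1$ with the following property. For every $\lambda\in L$ there is an odd analytic map $f_\lambda:C[R]\to A$ which reduces to $N\lambda$ and satisfies $f_\lambda^*\omega=N\nu_\lambda$.*

*Proof.* (a) Let $\chi(T)=T^2-aT+p$ be the Frobenius polynomial of $E_0$, and put $\mathcal R=\mathbb Q_p[T]/(\chi)$, with $T$ acting by $\varphi$. Since $a^2\neq4p$, the first cohomology of $E_0$ is free of rank one over $\mathcal R$.

Up to isogeny, $J_0$ and $A_0$ are powers of $E_0$. Every matrix of polynomials in Frobenius defines a homomorphism between such powers. Hence
$$L\otimes\mathbb Q_p\longrightarrow\operatorname{Hom}_{\mathcal R}\big(H^1_{\rm dR}(A),H^1_{\rm dR}(C)\big)$$
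is surjective. By $(*)$, a $\mathbb Q_p$-basis of $\mathrm{Fil}$ is an $\mathcal R$-basis of $H^1_{\rm dR}(A)$. Restriction to $\mathrm{Fil}$ therefore identifies the target with $\operatorname{Hom}(\mathrm{Fil},H^1_{\rm dR}(C))=H_C\otimes\mathfrak a$.

(b) Cover $C_0$ by two affine open sets, and let $U_1,U_2\subset C$ be the affinoids above them. The model of $A$ is smooth, so $\lambda$ lifts on each of the two formal affine opens. This gives maps $\lambda_i:U_i\to A$.

On $U_1\cap U_2$ we have $\lambda_1\equiv\lambda_2\pmod p$. So $\ell=\log(\lambda_1-\lambda_2)$ is an analytic $\mathfrak a$-valued function there. The Čech–de Rham cocycle
$$(\lambda_1^*\omega,\ \lambda_2^*\omega;\ \ell)$$
represents $\lambda^*[\omega]$. This is the usual description of crystalline pullback by local lifts (cf. [BO], [Ka1]). Indeed, on the tube of the diagonal in $A\times A$, the function $\log(x_1-x_2)$ is the primitive of $\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega$ that vanishes on the diagonal.

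For large $m$, this cocycle and $(\nu_\lambda,\nu_\lambda;0)$ thus have the same class in the hypercohomology of $\mathcal O(m\infty)\to\Omega^1((m+1)\infty)$. By GAGA, our affinoid cover computes that hypercohomology. So there are $\mathfrak a$-valued meromorphic functions $k_i$ on $U_i$, with poles only at $\infty$, such that
$$\lambda_i^*\omega-\nu_\lambda=dk_i,\qquad \ell=k_1-k_2.$$

The function $k_i$ is bounded on $U_i\cap C[R]$. For large $n$ the maps
$$p^n\lambda_i-\exp(p^nk_i):U_i\cap C[R]\longrightarrow A\tag{2.2}$$
are therefore defined. They agree on the overlap, since $\exp(p^n\ell)=p^n(\lambda_1-\lambda_2)$ for large $n$. They glue to a map $f'$ which reduces to $p^n\lambda$ and satisfies $f'^*\omega=p^n\nu_\lambda$.

The map $f'-f'\circ\iota$ has the required properties, with $N=2p^n$. Carry this out for a basis of $L$ with a common $n$, and extend additively. ∎

**Remark 2.3.** If a model curve $E$ of genus one has no complex multiplication, then $A=E$ satisfies $(*)$.

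Suppose not. Then $\varphi(\mathrm{Fil})=\mathrm{Fil}$, so $\nu_\lambda$ is holomorphic when $\lambda$ is Frobenius. The $k_i$ can then be taken holomorphic, and (2.2) defines an analytic map $E\to E$ on the whole curve. By GAGA it is algebraic. It reduces to $p^n\lambda$, which is not multiplication by an integer, so $E$ has complex multiplication.

Call a subset $S\subset L$ **dense** if it meets every coset of $p^mL$, for every $m$.

**Lemma 2.4.** *For every proper closed subset $Z\subset A_0$, the set $\{\lambda\in L:\lambda(C_0)\not\subset Z\}$ is dense.*

*Proof.* Choose a non-constant map $e:C_0\to E_0$ with $e(\infty)=0$, and an isogeny $\psi:E_0^g\to A_0$. Let $\xi$ be the generic point of $C_0$. The point $e(\xi)$ has infinite order. So the points
$$\psi\big(n_1e(\xi),\dots,n_ge(\xi)\big),\qquad n_i\in p^m\mathbb Z,$$
are Zariski dense in $A_0$ over $\mathbb F_p(C_0)$. For a given $\lambda_0\in L$, they cannot all lie in $Z-\lambda_0(\xi)$. ∎

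## 3. Patching infinitely many pieces

Assume $(*)$. Fix a finite set of model curves and a constant $M$ valid for all of them. Let $R\ge M^3$ and $\rho=R^2$. Let $N$ be an integer as in Lemma 2.2(b), valid for all the models. For $k\ge0$, define annuli in the $z$-line by
$$V_k=\{R^{-1}\le|z|/\rho^k\le R\},\qquad V_k'=\{(MR)^{-1}\le|z|/\rho^k\le MR\}.$$
Together with $V_{-1}=\{|z|\le R^{-1}\}$, the $V_k$ form an admissible cover of $\mathbb A^1$. Consecutive members meet in a circle, and the others are disjoint.

**Definition.** An entire function $F$ over $\mathbb Q_p$ is a **chain** if:

1. $F$ has exactly one zero, counted with multiplicity, in $\{|z|\le M^{-1}\}$;
2. for each $k\ge0$ we have $F=e_k^2\,P_k(u_k)$ on $V_k'$. Here $C_k:y^2=P_k(u)$ is one of the models, $e_k$ is a unit, and $u_k$ is an isomorphism from $V_k'$ onto $\{(MR)^{-1}\le|u|\le MR\}$ with $|u_k|=|z|/\rho^k$.

Let $F$ be a chain, and let $Y$ be the smooth analytic curve $w^2=F(z)$, with involution $w\mapsto-w$. The substitution $u=u_k$, $y=w/e_k$ identifies the parts of $Y$ over $V_k$ and $V_k'$ with $C_k[R]$ and $C_k[MR]$. Write $H_k,L_k,\Pi_k,h_k$ for the objects of §2 attached to $C_k$.

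**Theorem 3.1.** *Let dense subsets $S_k\subset L_k$ be given for all $k\ge0$. Then there are elements $\lambda_k\in S_k$ and an odd analytic map $f:Y\to A$ whose restriction to $C_k[R]$ reduces to $2N\lambda_k$ for every $k$.*

The odd forms on $Y$ are the $\eta=a(z)\,dz/w$ with $a$ entire. Call $\eta$ a *polynomial form* if $a$ is a polynomial. The norm of $\eta$ on $C_k[MR]$ is
$$\|\eta\|_k=\sup_{V_k'}\Big|\,a\,\frac{dz}{du_k}\,e_k^{-1}\Big|.$$
For fixed $k$ it is equivalent to the supremum norm of $a$ on $\{|z|\le MR\rho^k\}$. Hence the forms for which $\|\eta\|:=\sup_k\|\eta\|_k$ is finite form a Banach space.

**Lemma 3.2.** *Every polynomial form has finite norm.*

*Proof.* Since $|z|=\rho^k|u_k|$, Cauchy's estimate gives $|dz/du_k|\le\rho^k$. The absolute value of the unit $e_k$ depends only on $r=|z|$, and
$$|e_k|_r^2=\frac{|F|_r}{|P_k|_{r/\rho^k}}\ \ge\ c\,|F|_{\rho^k/(MR)},$$
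with $c>0$ independent of $k$.

The function $F$ has zeros in every $V_k$, so it is not a polynomial. Thus $|F|_r$ grows faster than every power of $r$. It follows that $\|z^j\,dz/w\|_k\to0$ as $k\to\infty$, for each $j$. ∎

**Lemma 3.3.** *For each $m\ge0$, the map $(\Pi_0,\dots,\Pi_m)$ from polynomial forms to $H_0\oplus\dots\oplus H_m$ is surjective.*

*Proof.* This map extends continuously to the odd forms on the part of $Y$ over $\Delta=\{|z|\le MR\rho^m\}$. Polynomial forms are dense among these, and the target is finite-dimensional, so the two images coincide. By induction on $m$, it suffices to find, for each $\nu\in H_m$, an odd form over $\Delta$ with image $(0,\dots,0,\nu)$.

The form $\nu$ is regular on the disc (2.1) of $C_m$. So it has an odd primitive on the smaller disc $\{|u|\le M^{-2}\}$. Thus, over the annulus
$$(MR)^{-1}\le|z|/\rho^m\le M^{-2},$$
we can write $\nu=d(bw)$ with $b=b(z)$ analytic.

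Split the Laurent series as $b=b_++b_-$, according to non-negative and negative powers of $z$. Define
$$\eta=\begin{cases}d(b_+w)&\text{over }\{|z|\le M^{-2}\rho^m\},\\ \nu-d(b_-w)&\text{over }V_m'.\end{cases}$$
The two expressions agree on the overlap. Since $R\ge M^3$, the first region contains $V_k'$ for all $k<m$. Lemma 2.1 now gives $\Pi_k\eta=0$ for $k<m$, and $\Pi_m\eta=\nu$. ∎

*Proof of Theorem 3.1.* From now on forms take values in $\mathfrak a$.

**Step 1: a uniform smallness bound.** By condition 1, the part of $Y$ over $\{|z|\le M^{-1}\}$ is a disc with coordinate $w$. By condition 2, the zero of $F$ in this region lies in $V_{-1}$. So the part of $Y$ over $V_{-1}$ is a strictly smaller concentric disc. On it, every global odd form $\eta$ has an odd primitive $h_{-1}(\eta)$, which depends continuously on $\eta$ for the norm $\|\cdot\|_0$.

Let $\Lambda_k\subset H_k\otimes\mathfrak a$ be the $\mathbb Z_p$-span of the forms $N\nu_\lambda$, $\lambda\in L_k$. It is open by Lemma 2.2(a), and $\{N\nu_\lambda:\lambda\in S_k\}$ is dense in it.

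There are only finitely many models. So there is $\delta>0$ such that $\|\eta\|\le\delta$ implies:

- $\Pi_k\eta\in\Lambda_k$ for all $k\ge0$;
- $h_k(\eta)$ takes values in the domain of $\exp$ for all $k\ge-1$.

**Step 2: making the periods integral.** We construct polynomial forms $\theta_m$ and elements $\lambda_m\in S_m$, for $m\ge0$, such that
$$\|\theta_m\|\le\delta p^{-m},\qquad \Pi_k\theta_m=0\ \ (k<m),\qquad \Pi_m(\theta_0+\dots+\theta_m)=N\nu_{\lambda_m}.$$

By Lemma 3.3, $\Pi_m$ has a linear section $s_m$ with values in the polynomial forms killed by $\Pi_0,\dots,\Pi_{m-1}$. Its source is finite-dimensional, so $s_m$ is bounded for $\|\cdot\|$ by Lemma 3.2.

Suppose $\theta_0,\dots,\theta_{m-1}$ have been chosen. Their sum has norm at most $\delta$, so $v=\Pi_m(\theta_0+\dots+\theta_{m-1})$ lies in $\Lambda_m$. Choose $\lambda_m\in S_m$ with $N\nu_{\lambda_m}$ so close to $v$ that $\theta_m=s_m(N\nu_{\lambda_m}-v)$ has norm at most $\delta p^{-m}$.

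The sum $\eta=\sum_m\theta_m$ is then an odd form on $Y$, with $\|\eta\|\le\delta$ and $\Pi_k\eta=N\nu_{\lambda_k}$ for all $k\ge0$.

**Step 3: integration and gluing.** Define odd maps on the parts of $Y$ over the $V_k$ by
$$f_{-1}=\exp h_{-1}(\eta),\qquad f_k=f_{\lambda_k}+\exp h_k(\eta)\quad(k\ge0).$$
All of them pull $\omega$ back to $\eta$. For $k\ge0$, the map $f_k$ reduces to $N\lambda_k$.

The common domain of $f_{k-1}$ and $f_k$ is $\{|u|=R^{-1}\}\subset C_k$. By (2.1) it is a circle in the coordinate $y$, so it is smooth and geometrically connected. The map $f_k-f_{k-1}$ has zero differential there. In characteristic zero it is therefore constant near a point, and hence constant by the identity theorem.

A constant odd map is a point of $A[2]$. So the maps $2f_k$ agree on the overlaps, and they glue to the required $f$. ∎

## 4. Kummer varieties

**Theorem 4.1.** *Let $E/\mathbb Q_p$ be an elliptic curve with good reduction $E_0$ and a rational point of order $2$. Let $A/\mathbb Q_p$ have good reduction of type $E_0$ and satisfy $(*)$. Then $A/\{\pm1\}$ contains a Zariski dense entire curve defined over $\mathbb Q_p$.*

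*Proof.* Take as the only model curve
$$E:\ y^2=P(u)=u(u^2+\alpha u+\beta).$$
Put $Q(u)=(u^2+\alpha u+\beta)/\beta$. For a large integer $s$, set $q=\beta p^{2s}$, $\rho=|q|^{-1}$ and $R=\rho^{1/2}$. Define
$$F(z)=\beta z\prod_{j\ge0}Q(q^jz).$$

We check that $F$ is a chain. Its only zero in $\{|z|\le M^{-1}\}$ is the simple zero $z=0$. On $V_k'$ put $u_k=q^kz$. There we have
$$Q(q^jz)=1+O(M/R)\quad(j>k),\qquad Q(q^jz)=\beta^{-1}(q^jz)^2\big(1+O(M/R)\big)\quad(j<k),$$
with constants depending only on $E$. Hence
$$F=(q\beta)^{-k}\Big(\prod_{j<k}q^jz\Big)^2(1+\varepsilon_k)\,P(u_k).$$
For large $s$ we have $\sup|\varepsilon_k|<|4|$ for all $k$. The binomial series then shows that $1+\varepsilon_k$ is the square of a unit. Also $q\beta=(\beta p^s)^2$. So $F$ is a chain.

The $\mathbb F_p$-variety $A_0$ has countably many proper closed subsets. List them as $Z_0,Z_1,\dots$, and put
$$S_k=\{\lambda:(2N\lambda)(E_0)\not\subset Z_k\}.$$
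This set is dense, by Lemma 2.4 applied to $[2N]^{-1}Z_k$. Let $f:Y\to A$ be given by Theorem 3.1.

Suppose $f(Y)$ lies in a proper closed subset of $A$. The closure of that subset in the model of $A$ has a special fibre of dimension less than $g$. This special fibre is some $Z_k$. The points of $C_k[R]$ reduce onto a cofinite subset of $E_0$, so $(2N\lambda_k)(E_0)\subset Z_k$. This contradicts $\lambda_k\in S_k$. Hence $f(Y)$ is Zariski dense.

Since $f$ is odd, the composite $Y\to A\to A/\{\pm1\}$ is invariant under $\iota$. It therefore factors through $Y/\iota=\mathbb A^1$. ∎

*Proof of Theorem B.* By Remark 2.3, $E$ satisfies $(*)$, and so does $E^g$. Suppose the model of $A$ is isomorphic to $\mathcal E^g$ modulo $p^n$. Then the two Hodge filtrations in $H^1_{\rm cris}(E_0^g/\mathbb Z_p)$ agree modulo $p^n$, because the comparison with de Rham cohomology holds over $\mathbb Z/p^n$ [BO].

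Condition $(*)$ says that $\det(v_1,\dots,v_g,\varphi v_1,\dots,\varphi v_g)\ne0$ for a basis $(v_i)$ of the filtration. It therefore holds for $A$ once $n$ is large. Now apply Theorem 4.1. ∎

For every $p$ there is a curve $E$ as in Theorem B. The curves $y^2=x(x+1)(x\pm16)$ have the integral models
$$y^2+xy=x^3\pm(4x^2+x),$$
with discriminants $15^2$ and $17^2$. So at least one of them has good reduction at $p$. Their $j$-invariants $241^3/15^2$ and $273^3/17^2$ are not integers, so neither has complex multiplication.

## 5. Proof of Theorem A

We use the following result of Pirola [Pi]; see also the introduction of [Vo18].

> A very general complex principally polarized abelian threefold contains no curve whose normalization has a map of degree at most $2$ onto $\mathbb P^1$.

The Kummer variety of such a threefold contains no rational curve, since a component of the preimage of one would be a curve of the excluded kind.

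**Proposition 5.1.** *For every $p$ there is an abelian threefold $A/\mathbb Q_p$ such that $W=A/\{\pm1\}$ has a Zariski dense entire curve over $\mathbb Q_p$, but no rational curve over any algebraically closed extension.*

*Proof.* Choose $\mathcal E$ as in Theorem B. Let $S$ be the moduli scheme of principally polarized abelian threefolds with a linear rigidification [MFK, Chapter 7]. It is smooth over $\mathbb Z$ and over the moduli stack. It has a point $s_0\in S(\mathbb Z_p)$ corresponding to $\mathcal E^3$.

For any $n$, the points $s\equiv s_0\pmod{p^n}$ form a non-empty open subset of the $p$-adic manifold $S(\mathbb Q_p)$. By Baire's theorem, one of them lies on none of the countably many nowhere dense closed subsets of $S_{\mathbb Q}$. Let $A$ be the corresponding threefold. For large $n$, Theorem B gives the entire curve.

The moduli point of $A$ is generic over $\mathbb Q$. Choose an abstract embedding $\mathbb Q_p\hookrightarrow\mathbb C$. The complex points of the moduli space that are generic over $\mathbb Q$ are all conjugate under $\operatorname{Aut}(\mathbb C)$, and Pirola's theorem applies to some of them. Hence $W_{\mathbb C}$ has no rational curve.

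The scheme of morphisms $\mathbb P^1\to W$ is locally of finite type. So the same holds over every algebraically closed extension of $\mathbb Q_p$. ∎

The threefold $W$ has isolated singularities, formally isomorphic to $\mathbb A^3/\{\pm1\}$ and hence of embedding dimension $6$. In any projective embedding, its secant variety has dimension at most $7$, and the union of its embedded tangent spaces has dimension at most $6$. A general linear projection over $\mathbb Q_p$ therefore embeds $W$ in $\mathbb P^7$.

Theorem A now follows from the next proposition. Its smoothness part is an instance of the Bertini theorem of [KA]. The rest adapts the method of Clemens [Cl] and Voisin [Vo96].

**Proposition 5.2.** *Let $h_1,\dots,h_r$ be forms of degree $e$ over $\mathbb Q_p$ that generate the ideal sheaf of $W\subset\mathbb P^7$. Let $k_0$ be the field generated by their coefficients. Let $d>6e+8$, and let $G_1,\dots,G_r$ be forms of degree $d-e$ over $\mathbb Q_p$ whose coefficients are algebraically independent over $k_0$. Then*
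$$X=\Big\{\sum_ih_iG_i=0\Big\}$$
*is smooth, and every rational curve on $X$, over any algebraically closed extension, lies in $W$.*

Such $G_i$ exist because $k_0$ is countable.

*Proof.* Work over $\overline{k_0}$. Let $\mathsf S_j$ be the space of forms of degree $j$, and put $\Sigma=(\mathsf S_{d-e})^r$. Let $\mathcal X\subset\mathbb P^7\times\Sigma$ be the universal hypersurface $\Psi=\sum h_iG_i=0$. It suffices to treat the geometric generic fibre of $\mathcal X\to\Sigma$.

*Smoothness.* The generic fibre is smooth outside $W$ by Bertini's theorem. At $x\in W$ we have $d\Psi_x=\sum G_i(x)\,dh_{i,x}$. So singularity at $x$ imposes $7-\dim T_xW$ independent linear conditions on $\Sigma$. This number is $4$ on the three-dimensional smooth locus of $W$, and $1$ at the finitely many singular points. Hence the generic fibre is smooth.

*Vector fields.* Let $X'$ be a smooth fibre over a closed point, and put $\mathcal T=T_{\mathcal X}|_{X'}$. We claim that $\mathcal T(e)$ is generated by global sections at each $x\in X'\setminus W$. We may assume $h_1(x)\ne0$.

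Let $\mu:\mathsf S_{d-e}\otimes\mathsf S_e\to\mathsf S_d$ be multiplication. A tuple
$$(v;\Gamma_1,\dots,\Gamma_r),\qquad v\in H^0(T_{\mathbb P^7}(e)),\quad\Gamma_i\in\mathsf S_{d-e}\otimes\mathsf S_e,$$
defines a section of $\mathcal T(e)$ if $v(\Psi)+\sum h_i\,\mu(\Gamma_i)=0$. Its value at $x$ is obtained by evaluating $v$ and the second tensor factors. We use three kinds of such tuples. Entries that are not mentioned are zero.

- Take $v=h_1v_0$ for a linear vector field $v_0$, and $\Gamma_1$ with $\mu(\Gamma_1)=-v_0(\Psi)$. Their values project onto a spanning set of $T_x\mathbb P^7$.
- For $i\ne1$ and $G\in\mathsf S_{d-e}$, take $\Gamma_i=G\otimes h_1$ and $\Gamma_1=-G\otimes h_i$. These give arbitrary values in the $i$-th factor of $\Sigma$.
- Let $l,l'$ be linear forms with $l(x)=0\ne l'(x)$, and let $G\in\mathsf S_{d-e-1}$. Take $\Gamma_1=Gl\otimes l'^{\,e}-Gl'\otimes l\,l'^{\,e-1}$. Their values span the forms in the first factor that vanish at $x$.

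Using the first two kinds, any vector of $\mathcal T_x$ can be reduced to one supported in the first factor of $\Sigma$. Such a vector is a form vanishing at $x$, so it is covered by the third kind. This proves the claim.

*Rational curves.* Suppose the geometric generic fibre contains a rational curve not lying in $W$. Spreading out and using generic smoothness, we obtain an étale map $\Sigma'\to\Sigma$ and a $\Sigma$-morphism $c:\mathbb P^1\times\Sigma'\to\mathcal X$. Its general member $c_0:\mathbb P^1\to X'$ is a non-constant map to a smooth fibre, with image not contained in $W$.

The derivative of $c$ along $\Sigma'$ splits the sequence
$$0\to c_0^*T_{X'}\to c_0^*\mathcal T\to\Sigma\otimes\mathcal O_{\mathbb P^1}\to0.$$
So $c_0^*(T_{X'}(e))$ is a quotient of $c_0^*(\mathcal T(e))$. By the claim it is generically generated by global sections, and so has non-negative degree. But its degree is
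$$(8-d+6e)\deg c_0^*\mathcal O(1)<0.$$
This is a contradiction. ∎

## 6. Proof of Theorem C

Put $m=n-1$, and consider the curves
$$E:\ y^2=u^3-u,\qquad C:\ y^2=u^5+u.$$

**Kodaira dimension.** The $n$-fold is birational to the quotient of $E\times C^m$ by the group of even products of the $n$ hyperelliptic involutions. The forms
$$t_1^{\alpha_1}\cdots t_m^{\alpha_m}\,\frac{dt_1\wedge\dots\wedge dt_m\wedge dx}{y},\qquad\alpha_i\in\{0,1\},$$
pull back to regular forms on $E\times C^m$. Taking traces shows that they are regular on every smooth projective model. Their ratios include $t_1,\dots,t_m$, so $\kappa\ge m$. The projection to $(t_1,\dots,t_m)$ has generic fibre of genus one, so $\kappa=m$.

**The model curves.** Both curves have good reduction at $p$. Since $p\equiv3\pmod4$, the reduction $E_0$ has Frobenius polynomial $T^2+p$. This has no root in $\mathbb Q_p$, so $A=E$ satisfies $(*)$.

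The formulas $U=u+u^{-1}$ and $V=y(u\pm1)/u^2$ map $C$ to the elliptic curves $V^2=(U\pm2)(U^2-2)$. The forms $dU/V$ pull back to the independent forms $(u\mp1)\,du/y$. So the Jacobian of $C$ is isogenous to the product of these two curves.

Both have $j=8000$, that is, complex multiplication by $\mathbb Z[\sqrt{-2}]$. The prime $p$ is inert in this ring and $p\ge7$, so both reductions have trace zero. By Tate's isogeny theorem they are isogenous to $E_0$. Thus $E$ and $C$ are model curves.

**The chain.** Let $q=p^{2s}$ with $s$ large, $\rho=|q|^{-1}$ and $R=\rho^{1/2}$. For $j\ge0$ and $1\le i\le m$, put
$$B_j(z)=\frac{(1-q^{4j-1}z)(1+q^{4j+3}z)}{1-(q^{4j+1}z)^2},\qquad \tau_i=q\prod_{j\equiv i\ (\mathrm{mod}\ m)}B_j=\frac{G_i}{D_i}.$$
Here $D_i$ is the product of the denominators, so $G_i$ and $D_i$ are entire. Define the entire function
$$F=\prod_{i=1}^mD_i^6(\tau_i^5+\tau_i)=\prod_{i=1}^mG_iD_i(G_i^4+D_i^4).$$

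Write $\approx$ for equality up to a factor $1+\varepsilon$ with $\sup|\varepsilon|<1$. Such a factor is the square of a unit, because $p$ is odd. On $V_k'$, with $v=q^kz$, we have:

| $k$ | $4j-1$ | $4j$ | $4j+1$ | $4j+2$ | $4j+3$ | other |
|---|---|---|---|---|---|---|
| $B_j\approx$ | $1-v$ | $-\dfrac vq$ | $\dfrac{v}{q^2(v^2-1)}$ | $\dfrac1{qv}$ | $\dfrac{1+v}v$ | $1$ |

If $\tau_i\approx q$ on $V_k'$, the $i$-th factor of $F$ is the square of a unit there. The remaining factors give condition 2 as follows.

- If $k$ is even, exactly one $\tau_i$ satisfies $\tau_i\approx-v$ or $\tau_i\approx1/v$. Take $u_k=\tau_i$ or $u_k=1/\tau_i$ accordingly. Then $F$ is the square of a unit times $u_k^5+u_k$.
- If $k\equiv1\pmod4$, one index $i$ has $1/\tau_i\approx q(v^2-1)/v$, which has absolute value at most $M/R<1$. Its factor in $F$ is $G_i^6\tau_i^{-1}(1+\tau_i^{-4})$, and $G_i$ is a unit. So $F$ is the square of a unit times $u_k^3-u_k$, with $u_k=v$.
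- If $k\equiv3\pmod4$, then $|\tau_i|\le M/R$ for all $i$, all $D_i$ are units, and $\prod_i\tau_i\approx q^m(1-v^2)/v$. So $F$ is the square of a unit times $u_k^3-u_k$, with $u_k=-v$.

On $\{|z|\le M^{-1}\}$ we have $\tau_m\approx q-z$, and $\tau_i\approx q$ for $i\ne m$. So $F$ has just the simple zero $z=q$ there. Hence $F$ is a chain.

**The entire curve.** Let $S_k=\{\lambda\in L_k:\deg\lambda>k^2\}$. The degree is a positive definite quadratic form on $L_k$, so $S_k$ is cofinite and hence dense. Theorem 3.1 gives a non-constant odd map $f=(x,y_E):Y\to E$.

The functions $x$ and $y=y_Ew/\prod_iD_i^3$ are invariant under $\iota$. So they are meromorphic functions of $z$, and they satisfy
$$y^2=(x^3-x)\prod_i(\tau_i^5+\tau_i).$$
It remains to show that $\tau_1,\dots,\tau_m,x$ are algebraically independent.

**The $\tau_i$ are independent.** Let $\sigma$ be the substitution $z\mapsto q^{4m}z$. Since $\sigma B_j=B_{j+m}$, each quotient $\sigma\tau_i/\tau_i$ is a rational function.

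Suppose the Laurent monomials $\tau^\alpha$, $\alpha\in\mathbb Z^m$, are linearly dependent over $\mathbb Q_p(z)$. Take a shortest relation and normalize it as
$$1+\sum_{\alpha\ne0}r_\alpha\tau^\alpha=0.$$
Applying $\sigma$ and subtracting gives a shorter relation, which must be trivial. So each term $r_\alpha\tau^\alpha$ is $\sigma$-invariant, and its Laurent expansion at $0$ shows that it is constant. Thus some $\tau^\alpha$ with $\alpha\neq0$ is rational. But if $\alpha_i\ne0$, then $\tau^\alpha$ has a zero or pole at each of the infinitely many poles of $\tau_i$. This is a contradiction.

**The function $x$ is transcendental over $\mathbb Q_p(\tau_1,\dots,\tau_m)$.** Suppose not. Then there is a non-zero polynomial $a$ such that $a(\tau)/x$ is integral over $\mathbb Q_p[\tau_1,\dots,\tau_m]$. For even $k$, the $\tau_i$ have no poles in $V_k$. So $x$ has at most as many zeros in $V_k$ as $a(\tau)$, counted with multiplicity.

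Multiplying $a(\tau)$ by a power of $\prod_iD_i$ gives a non-zero entire function $\Phi$ with $\log|\Phi|_r=O((\log r)^2)$. By Jensen's formula, $\Phi$ has $O(\log r)$ zeros in $\{|z|\le r\}$. Hence $x$ has $O(k)$ zeros in $V_k$ for even $k$.

On the other hand, $f$ reduces on $C_k[R]$ to $2N\lambda_k$. The reduction of $x$ is therefore a rational function of degree $2\deg(2N\lambda_k)>2k^2$ on the special fibre of $C_k$. It has no zero at $u=0$ or $u=\infty$, because $2N\lambda_k$ sends both points to the origin. By Weierstrass preparation in the remaining residue discs, all its zeros lift, with multiplicity, to zeros of $x$ on $C_k[R]$.

Since $C_k[R]\to V_k$ has degree two, $x$ has more than $k^2$ zeros in $V_k$. This is a contradiction for large even $k$.

Thus $(\tau_1,\dots,\tau_m,x,y)$ defines a Zariski dense entire curve on every projective model. ∎
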